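\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\td}{\operatorname{tdim}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{Reduction of nuclear dimension to commutative subquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
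Let $A$ be a separable C*-algebra of finite nuclear dimension, and let $d$ be the supremum of the covering dimensions of the spectra of the commutative quotients of hereditary subalgebras of $A$. We prove that $d\le\dn A\le d+3$. It follows that, up to the additive constant three, nuclear dimension is subadditive on tensor products with any finite number of factors, and does not grow along composition series of any length. We also obtain the bound $\dim X+k+3$ for every crossed product $\mathrm C_0(X)\rtimes\Z^k$, and a bound for finitely generated nilpotent groups that depends only on the first Betti number.
\end{abstract}

\maketitle

\section{Introduction}

The nuclear dimension of Winter and Zacharias \cite{WZ} agrees with covering dimension on commutative C*-algebras. On noncommutative algebras, dimension can be far smaller than the dimension of the spaces used in the construction. Gong's reduction theorem \cite{Gong} is an early example. Santiago \cite{Santiago} showed that tensoring with the Razak--Jacelon algebra reduces any commutative algebra to dimension one, and asked what tensoring with the Jiang--Su algebra $\mathcal Z$ does to the various noncommutative dimensions. For nuclear dimension, bounds were found for $\mathcal Z$-stable algebras that are approximately homogeneous \cite{TW}, approximately subhomogeneous \cite{ENST}, simple and unital \cite{CETWW}, or $\mathcal O_\infty$-stable \cite{BGSW}. The general statement was obtained recently in \cite{OAI}: $\dn(A\otimes\mathcal Z)\le1$ for every separable nuclear $A$. The same paper proves a conjecture of Robert and Tikuisis \cite{RT}: a separable C*-algebra of finite nuclear dimension with no elementary subquotient is $\mathcal Z$-stable. Its nuclear dimension is therefore at most one.

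These results leave out algebras with elementary subquotients, and so every algebra with a finite-dimensional representation. For those, the general estimates grow with each step of a construction. If $A$ and $B$ have nuclear dimensions $m$ and $n$, then \cite{WZ} gives the bound $(m+1)(n+1)-1$ for $A\otimes B$, and $m+n+1$ for an extension of one by the other. The commutative case suggests $m+n$ and $\max(m,n)$. Sharp results have been proved for special extensions \cite{BW,GT,EFS}; see \cite[Section 22]{STW} for the general problem of computing nuclear dimension.

In this paper we prove a reduction theorem for all separable C*-algebras of finite nuclear dimension. It says that a large finite value always comes from a commutative algebra.

\begin{definition}
A \emph{commutative subquotient} of a separable C*-algebra $A$ is a nonzero commutative quotient $\mathrm C_0(Y)$ of a hereditary subalgebra of $A$. We write $\td A$ for the supremum of the covering dimensions of these spaces $Y$, and put $\td A=0$ if there are none.
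\end{definition}

This number depends only on the part of $\Prim A$ given by irreducible representations whose image contains the compact operators. It is a version of the topological dimension of Brown and Pedersen \cite{BP}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $A$ be a separable C*-algebra with $\dn A<\infty$. Then
\[
\td A\le\dn A\le\td A+3.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
The following statements hold.
\begin{enumerate}
\item If $A_1,\dots,A_r$ are separable nuclear C*-algebras, then
\[
\dn(A_1\otimes\dots\otimes A_r)\le\dn A_1+\dots+\dn A_r+3.
\]
\item If a separable C*-algebra $A$ has a composition series, finite or transfinite, whose factors have nuclear dimension at most $m$, then $\dn A\le m+3$.
\item For every action of $\Z^k$ on a second countable locally compact Hausdorff space $X$,
\[
\dn(\mathrm C_0(X)\rtimes\Z^k)\le\dim X+k+3.
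\]
\item If $G$ is a finitely generated nilpotent group and $b$ is the rank of $G/[G,G]$, then $b\le\dn\mathrm C^*(G)\le b+3$.
\end{enumerate}
\end{corollary}

Finiteness of the nuclear dimension in (iii) is due to Hirshberg and Wu \cite{HW1,HW2}, whose bound for $k=1$ is quadratic in $\dim X$. In (iv) it is due to Eckhardt and McKenney \cite{EM}, whose bound grows factorially with the Hirsch length. By (iv), nilpotent groups on two generators have nuclear dimension at most five, whatever their class. Theorem \ref{thm:main} also applies to the limits of recursive subhomogeneous algebras with no dimension growth studied in \cite{Santiago}, with no restriction on their ideals.

The finiteness hypothesis cannot be removed, since there are simple non-elementary algebras of infinite nuclear dimension. Some additive constant is needed, since $\td\mathcal Z=0$ and $\dn\mathcal Z=1$. We do not know whether $3$ can be lowered to $1$, and we do not obtain the exact bounds $m+n$ and $\max(m,n)$.

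The proof splits the unit into two approximately central parts. The first is supported near finitely many commutative subquotients. We show that it needs only $\td A+2$ colours, however many subquotients are involved. On the second part we construct commuting copies of the dimension drop algebra $Z_{2,3}$, and two more colours then suffice by \cite{OAI}. The main difficulty is that the element which separates the two parts has to commute with these copies. This is resolved in Proposition \ref{prop:round}.

Several tools are borrowed. Cutting a colour by a projection goes back to Winter \cite{Win}, and the use of Lin's theorem for this purpose to Brake and Winter \cite{BW}. Lemmas \ref{lem:factor} and \ref{lem:compare} adapt the analysis of central sequences in \cite{RT}. The study of tensor powers of algebras without characters originates in \cite{DT,KR2}. We claim no novelty for Proposition \ref{prop:power}: we recall that recent work of OpenAI on the questions of those two papers exploits tensor powers in a similar way. From \cite{OAI} we use only the bound $\dn(A\otimes\mathcal Z)\le1$, in the last step.

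Section 2 contains the preliminary results. Section 3 treats the two parts in turn, and then proves Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Preliminary definitions and results}

By an \emph{order zero map} we mean a completely positive contractive (c.p.c.) map that preserves orthogonality. Recall that $\dn A\le n$ if $\mathrm{id}_A$ is a point-norm limit of maps $\sum_{i=0}^n\phi_i\psi_i$, where $\psi_i\colon A\to F_i$ is c.p.c., $F_i$ is finite dimensional, and $\phi_i\colon F_i\to A$ has order zero. The indices $i$ are called colours. Requiring $\sum_i\phi_i$ to be contractive gives the decomposition rank \cite{KW}. We use freely the permanence properties proved in \cite{KW,WZ}.

The \emph{commutator ideal} of a C*-algebra is the intersection of the kernels of its characters. Cuntz classes are denoted by $[x]$. For $\gamma>0$, the function $f_\gamma$ is $0$ on $[0,\gamma/2]$, is $1$ on $[\gamma,\infty)$, and is linear in between.

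\subsection{Commutative subquotients}
Let $E\subseteq A$ be hereditary, and let $E\to\mathrm C_0(Y)$ be a surjection with kernel $N$. Let $I$ and $J$ be the ideals of $A$ generated by $E$ and $N$. Then $\mathrm C_0(Y)$ is a full hereditary subalgebra of $I/J$, so $Y$ is a locally closed subset of $\Prim A$. We also view a point of $Y$ as a state on $A$, namely the unique state extending the corresponding character of $E$. This state vanishes on $J$ and has $E$ in its multiplicative domain.

Call a primitive ideal \emph{elementary} if it is the kernel of an irreducible representation whose image contains the compact operators. All points of $Y$ are elementary.

\begin{lemma}\label{lem:tdim}
Let $A$ and $B$ be separable C*-algebras.
\begin{enumerate}
\item The elementary points of $\Prim A$ are covered by the spectra of countably many commutative subquotients.
\item If they are covered by countably many locally closed sets, each metrizable of dimension at most $d\ge0$, then $\td A\le d$.
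\item If $(I_\alpha)$ is a composition series of $A$, then $\td A\le\sup_\alpha\td(I_{\alpha+1}/I_\alpha)$.
\item If $A$ and $B$ are nuclear, then $\td(A\otimes B)\le\td A+\td B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $(a_k)$ be dense in $A_+$. If an irreducible representation $\pi$ has a rank one projection in its image, then $\pi((a_k-1/2)_+)$ has rank one for some $k$. So $\pi$ comes from a character of $\Her((a_k-1/2)_+)$.

(ii) Let $\mathrm C_0(Y)$ be a commutative subquotient. Each of the given sets meets $Y$ in an $F_\sigma$ subset of dimension at most $d$. Apply the countable sum theorem.

(iii) The sets $\Prim(I_{\alpha+1}/I_\alpha)$ are locally closed and cover $\Prim A$, and only countably many are nonempty. Apply (i) to each factor, and then (ii).

(iv) We have $\Prim(A\otimes B)=\Prim A\times\Prim B$, and every nonzero ideal of $A/P\otimes B/Q$ contains a nonzero ideal of the form $I\otimes J$ \cite[Section 2]{BK}. If $I\otimes J$ is an algebra of compact operators on a Hilbert space, then so are $I$ and $J$. Hence both coordinates of an elementary point are elementary. Apply (i), (ii), and the product inequality for covering dimension.
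\end{proof}

\subsection{Order zero maps and ultrapowers}
Order zero maps on $C$ correspond to $*$-homomorphisms on $\mathrm C_0(0,1]\otimes C$ \cite{WZ0}. Hence they preserve Cuntz inequalities and send commutator ideals into commutator ideals. If $C$ is unital, an order zero map has the form $\phi=\phi(1)\pi(\cdot)$, where the supporting $*$-homomorphism $\pi$ commutes with $\phi(1)$. For positive $f\in\mathrm C_0(0,1]$ we put $f(\phi)=f(\phi(1))\pi(\cdot)$.

Fix a free ultrafilter $\omega$ on $\mathbb N$. All limits in $m$ are taken along $\omega$. We need the stability of order zero maps in a form independent of the size of the domain.

\begin{lemma}\label{lem:stable}
Let $\phi_m\colon F_m\to A_m$ be c.p.c.\ maps from finite-dimensional into unital C*-algebras. If their ultraproduct has order zero, then there are order zero maps $\phi_m'$ with $\|\phi_m-\phi_m'\|\to0$.
\end{lemma}
\begin{proof}
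We drop the index $m$. Write $\phi=V^*\pi(\cdot)V$, where $\pi\colon F\to\M_N(\C)$ is a unital representation and $V$ is a column over $A$. For a unitary $u\in F$ put
\[
X=(V,\ \pi(u)V),\qquad D=VV^*-\pi(u)VV^*\pi(u)^*=XJX^*,
\]
where $J=\mathrm{diag}(1,-1)$. The entries of $X^*DX$ have the form $\phi(y)\phi(z)-\phi(yu)\phi(u^*z)$ with $y,z$ unitary, so they tend to $0$ uniformly in $u$. Hence so does $D^3=XJ(X^*DX)JX^*$. Averaging over $u$, we get a positive contraction $S$ commuting with $\pi(F)$ such that $\|S-VV^*\|<\delta$, where $\delta\to0$.

Put $e=f_{4\delta}(S)$, and take the polar decomposition $eV=(eVV^*e)^{1/2}U$. Since $eVV^*e\ge e(S-\delta)e\ge\delta e^2$, the element $S'=(S-4\delta)_+$ lies in $\Her(eVV^*e)$. Thus $W=S'^{1/2}U$ is a column over $A$ with $WW^*=S'$. Also $\|W-eV\|$ and $\|eV-V\|$ are $O(\delta^{1/2})$. The map $\phi'=W^*\pi(\cdot)W$ has order zero, because $WW^*$ commutes with $\pi(F)$.
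\end{proof}

From now until the end of Section \ref{sec:away}, \emph{$A$ is separable and unital, $\dn A\le n<\infty$, and $d=\td A$}. Write $\bA=A_\omega$, and $B^c=\bA\cap B'$ for $B\subseteq\bA$.

A subalgebra of $\bA$ is \emph{small} if it is generated by $\prod_\omega\G_m$, where each $\G_m\subset A$ is a compact set of contractions containing $1$. Passing to words of length at most $m$, we see that a small algebra lies in the closed linear span of a set of this form. Any two small algebras and any separable set lie in a common small algebra. We use Kirchberg's $\epsilon$-test \cite[Lemma 3.1]{KR1}: countably many norm conditions on a sequence, whose terms range over prescribed sets, can be met exactly if they can be met approximately. Commuting with a small algebra is one such condition.

A \emph{cell} is an ultraproduct $\phi\colon\bF\to\bA$ of order zero maps $\phi_m\colon F_m\to A$ with $F_m$ finite dimensional. Its range lies in a small algebra. Discarding the simple summands on which $\phi_m$ vanishes, and rescaling the others, makes $\phi_m$ isometric without changing its range. We then call the cell \emph{normalized}. In this case $\phi_m$ has a c.p.c.\ left inverse. On a summand with matrix units $e_{jl}$ it is $a\mapsto(\rho(\phi_m(e_{1j})a\phi_m(e_{l1})))_{j,l}$, where $\rho$ is a state with $\rho(\phi_m(e_{11}))=1$.

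A positive contraction $g$ is \emph{flat} over a unital subalgebra $B\subseteq\bA$ if $g\in B^c$ and $gB$ lies in the range of a normalized cell.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item Let $g$ be flat over $B$, with normalized cell $\phi$. There is an ultraproduct $\psi\colon\bA\to\bF$ of c.p.c.\ maps which has order zero on $B$ and satisfies
\begin{equation}\label{eq:module}
gb=\phi(\psi(b)),\qquad b\,\phi(\psi(1)z)=\phi(\psi(b)z)\qquad(b\in B,\ z\in\bF).
\end{equation}
\item If $B$ is small, there are $g_0,\dots,g_n$, flat over $B$, with $\sum_ig_i=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Compose $a\mapsto g^{1/2}ag^{1/2}$ with the left inverse of $\phi$ to get $\psi$. The first identity is then clear. The map $z\mapsto\phi(1)\phi(z)$ is isometric, so $(gb)(gb')=g(gbb')$ gives $\psi(b)\psi(b')=\psi(1)\psi(bb')$. Thus $\psi$ has order zero on $B$. The two sides of the second identity lie in $\overline{\bA\phi(1)}$, and both become $bg\phi(z)$ after right multiplication by $\phi(1)$. So they are equal.

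(ii) Choose $(n+1)$-coloured approximations $\phi_m\psi_m$ whose ultraproduct is the identity on $B$. Cutting down $F_m$, we may assume that $\kappa_m=\psi_m(1)$ is invertible. Let $\hat\psi$ and $\hat\phi$ be the ultraproducts of $\kappa_m^{-1/2}\psi_m(\cdot)\kappa_m^{-1/2}$ and $\phi_m(\kappa_m^{1/2}\cdot\kappa_m^{1/2})$. They are unital and completely positive, and $\hat\phi\hat\psi$ is the identity on $B$. By the Schwarz inequality, $\hat\psi(B)$ lies in the multiplicative domain of $\hat\phi$. If $1_i$ is the unit of colour $i$ and $g_i=\hat\phi(1_i)$, then $g_ib=bg_i=\hat\phi(1_i\hat\psi(b))=\phi_i\psi_i(b)$.
\end{proof}

\subsection{Relative commutants}

\begin{lemma}\label{lem:ultra}
Let $\bC=\prod_\omega C_m$, where each $C_m$ is separable and $\dn C_m\le n$.
\begin{enumerate}
\item Let $x=(x_m)\in\bC$ be a positive contraction such that $\chi_m(x_m)\to0$ for all characters $\chi_m$ of $C_m$. Then there are contractions $z_l,z_l'\in\bC$ with
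\[
x\le\sum_{l=0}^n\big|[z_l,z_l']\big|^{1/2}.
\]
\item If $x$ is a positive contraction in the commutator ideal of a hereditary subalgebra $E\subseteq\bC$, then the same inequality holds up to any $\epsilon>0$, with $z_l,z_l'\in E$.
\item If $x,y_0,\dots,y_n\in\bC_+$ and $(N+1)[x]\le N[y_l]$ for all $l$, then $[x]\le\sum_l[y_l]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may take $x_m$ in the commutator ideal $J_m$ of $C_m$, which has no characters. Fix $m$. By \cite[Proposition 3.2]{WZ}, $J_m$ has $(n+1)$-coloured approximations in which the maps $\psi$ are asymptotically of order zero. The components of $\psi(x_m)$ in one-dimensional summands tend uniformly to zero, since otherwise a weak$^*$ limit would be a nonzero multiple of a character. Discarding these summands, we get order zero maps $\phi_l\colon F_l\to J_m$ with $x_m\le\sum_l\phi_l(1)+1/m$, where $F_l$ has no one-dimensional summand. Suitable clock and shift matrices give unitaries $u,v\in F_l$ with $|[u,v]|\ge1$. Then $|[\phi_l(u),\phi_l(v)]|\ge\phi_l(1)^2$.

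(ii) Up to $\epsilon$, the element $x$ lies in the commutator ideal of $\Her((w-2\gamma)_+)$ for some $w=(w_m)\in E_+$ and $\gamma>0$. We have
\[
\Her((w-2\gamma)_+)\subseteq\prod\nolimits_\omega\Her((w_m-\gamma)_+)\subseteq E.
\]
Apply (i) to the middle algebra.

(iii) The algebras $C_m$ have this property by \cite[Theorem 1]{Rob}. Given $\epsilon>0$, there is $\gamma>0$ such that $(N+1)[(x_m-\epsilon)_+]\le N[(y_{l,m}-\gamma)_+]$ for $\omega$-almost all $m$. So there are columns $w_m$ with $w_m^*w_m=(x_m-2\epsilon)_+$ and $w_mw_m^*\in\Her(\bigoplus_l(y_{l,m}-\gamma)_+)$. They are bounded, and their class shows that $[(x-2\epsilon)_+]\le\sum_l[y_l]$.
\end{proof}

\begin{lemma}\label{lem:factor}
For every small $B$ there are a small algebra $\hat B\supseteq B$, subalgebras $\bC_i\subseteq\bA$, and positive contractions $a_i,c_i\in\hat B$, for $0\le i\le n$, such that:
\begin{enumerate}
\item $\bC_i$ is an ultraproduct of finite direct sums of hereditary subalgebras of $A$;
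\item $c_i\hat B^c\subseteq\bC_i$;
\item $a_i$ commutes with $\bC_i$, and $a_i\bC_i\subseteq B^c$;
\item $s=\sum_ia_ic_i$ satisfies $1/2\le s\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $g_i$, $\phi_i$, $\psi_i$ from Lemma \ref{lem:flat}. Let $\hat B$ be a small algebra containing $B$ and the ranges of the $\phi_i$, and put $\delta=1/(4n+4)$. Fix $i$ and drop it from the notation. Let $\pi_m$ be the supporting $*$-homomorphism of $\phi_m$, and let $\beta$ run over the simple summands of $F_m$. Put
\begin{equation}\label{eq:Cm}
C_m=\Her((\phi_m(1)-\delta)_+)\cap\pi_m(F_m)'\cong\bigoplus_\beta\Her((\phi_m(e_{11}^\beta)-\delta)_+).
\end{equation}
The isomorphism is given by compression with the $\pi_m(e_{11}^\beta)$. Set
\[
\bC=\prod\nolimits_\omega C_m,\qquad c=(\phi(1)-2\delta)_+,\qquad a=f_\delta(\phi)(\psi(1)).
\]

If $x\in\hat B^c$, then $c_m^{1/2}x_mc_m^{1/2}$ commutes asymptotically with the unitaries of $\pi_m(F_m)$, uniformly over these unitaries. Averaging gives (ii). Elements $y\in\bC$ commute with the range of $f_\delta(\phi)$. For $b\in B$, \eqref{eq:module} gives $ba=f_\delta(\phi)(\psi(b))=ab$. Hence $bay=y\,f_\delta(\phi)(\psi(b))=yab$, which is (iii). Finally, $0\le g_i-a_ic_i\le2\delta$, which gives (iv).
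\end{proof}

Thus $x\mapsto c_ix$ and $y\mapsto a_iy$ are order zero maps $\hat B^c\to\bC_i\to B^c$. The sum of their compositions is multiplication by the invertible element $s\in\hat B\cap B^c$. Note also that $a_i^{1/2}\bC_i\subseteq B^c$, since this set lies in the C*-algebra generated by $a_i\bC_i$.

\begin{lemma}\label{lem:compare}
Let $B$ and $\hat B$ be as above, let $H\in\hat B^c$ be a positive contraction, and put $M=2(n+1)^2$. Let $x,y_1,\dots,y_M$ be positive contractions in $\hat B^c\cap\{H\}'$, with the $y_l$ pairwise orthogonal. If $(N+1)[x]\le N[y_l]$ in this algebra for all $l$, then $[x]\le[\sum_ly_l]$ in $B^c\cap\{H\}'$.
\end{lemma}
\begin{proof}
Replace $x$ by $(x-\epsilon)_+$, and each $y_l$ by a suitable $(y_l-\gamma)_+$. It then suffices to prove $[x]\le[p]$ for a positive contraction $p\in\hat B^c\cap\{H\}'$ with $py_l=y_l$ for all $l$. Divide the $y_l$ into $2(n+1)$ groups of size $n+1$, and call the sums of the groups $Y_{i,0},Y_{i,1}$, for $0\le i\le n$.

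Let $(u_j)$ be the partition of unity of $[0,1]$ by tent functions of mesh $\eta$. Write $Y_{i,j}$ for $Y_{i,0}$ or $Y_{i,1}$ according to the parity of $j$. Multiplication by $c_iu_j(H)$ is an order zero map from $\hat B^c\cap\{H\}'$ to $\bC_i$. By Lemma \ref{lem:ultra}(iii) there are $w_{ij}\in\bC_i$ with
\[
w_{ij}^*w_{ij}=(c_iu_j(H)x-\eta^2)_+,\qquad w_{ij}w_{ij}^*\in\Her(c_iu_j(H)Y_{i,j}).
\]
Put $v=\sum_{i,j}a_i^{1/2}w_{ij}\in B^c$. The summands have orthogonal ranges, so $\|v^*v-sx\|=O(\eta)$. Also $pv=v$. Each summand is supported on both sides in a spectral interval of $H$ of length $2\eta$. For fixed $i$ and fixed parity of $j$ these intervals have disjoint interiors, so $\|[v,H]\|=O(\eta)$. The $\epsilon$-test gives $v\in B^c\cap\{H\}'$ with $v^*v=sx$ and $pv=v$. Hence $[x]=[sx]\le[p]$.
\end{proof}

\subsection{Tensor powers}
Tensor products in this subsection are maximal.

\begin{proposition}\label{prop:power}
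Let $U$ be a separable unital C*-algebra without characters, and let $M\ge1$. For some $L$ and $N$ there are an order zero map $\phi\colon\M_2\to U^{\otimes L}$ and pairwise orthogonal positive contractions $y_1,\dots,y_M\in U^{\otimes L}$ such that
\[
\phi(e_{11})y_l=y_l,\qquad(N+1)[1-\phi(1)]\le N[y_l]\qquad(1\le l\le M).
\]
\end{proposition}
\begin{proof}
An irreducible representation $\pi$ of a tensor product restricts to commuting factor representations $\pi_l$. By the Murray--von Neumann lemma, the algebraic tensor product of their images is represented faithfully. We use this in the first two steps.

\emph{Step 1: some tensor power contains a self-adjoint element that is non-scalar in every irreducible representation.}
Choose a finite-dimensional real subspace $V\subset U_{\mathrm{sa}}$, containing $1$, whose commutators generate $U$ as an ideal. Let $\pi$ be an irreducible representation of $U^{\otimes L}$. Then $\dim\pi_l(V)\ge2$ for each $l$. So there are $\alpha_l,\beta_l\in V^*$, vanishing on $V\cap\ker\pi_l$, with $\alpha_l(1)=1$, $\beta_l(1)=0$ and $\beta_l\ne0$.

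If $h\in V^{\otimes L}$ and $\pi(h)$ is scalar, then $h$ is annihilated by each tensor product of these functionals in which some $\beta_l$ occurs. These are $2^L-1$ independent linear conditions, and they depend smoothly on at most $2L\dim V$ real parameters. When $2^L-1>2L\dim V$, the set of all such $h$, for all $\pi$ together, has measure zero. Take $h$ outside it.

\emph{Step 2: for every $r$, some tensor power contains $r$ pairwise orthogonal full positive elements.}
Scale $h$ so that $\|h\|\le1/2$. The diameter of the spectrum of $h$ is a positive lower semicontinuous function on the compact primitive ideal space. So it is at least some $\theta>0$ in every nonzero representation. Let $\bar h$ be the sum of the $L'$ copies of $h$ in the $L'$-th tensor power. In an irreducible representation, the spectrum of $\bar h$ is the sum of the spectra of the copies. Its diameter is therefore at least $L'\theta$, and its gaps have length at most $1$. Take $r$ orthogonal nonnegative continuous functions of period $2r$, each strictly positive on a closed interval of length $1$. If $L'\theta\ge2r+1$, applying them to $\bar h$ gives full elements.

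\emph{Step 3: some tensor power $U_0$ admits an order zero map $\phi_0\colon\M_2\to U_0$ and a full positive element $e$ with $\phi_0(e_{11})e=e$.}
Each irreducible representation of $U$ is nonzero on some element of square zero. Indeed, take an element of $bUb'$, where $b,b'$ are orthogonal positive elements with nonzero images. So finitely many square-zero elements $w_1,\dots,w_r$ generate $U$ as an ideal. With $e_1,\dots,e_r$ from Step 2, the element $\sum_jw_j\otimes e_j$ is full and has square zero. Its polar decomposition and functional calculus give $\phi_0$ and $e$.

\emph{Step 4.}
We use the standard way of joining two order zero maps $\phi_1,\phi_2$ on $\M_2$ with commuting ranges. They define a unital $*$-homomorphism on the algebra of continuous functions $[0,1]^2\to\M_2\otimes\M_2$ that take values in $\M_2\otimes1$ when $t=0$, and in $1\otimes\M_2$ when $s=0$. Let $(u_r)_{0\le r\le1}$ be a unitary path from $1$ to the flip. The functions $(s+t-st)\,u_{t/(s+t)}(z\otimes1)u_{t/(s+t)}^*$, for $z\in\M_2$, give an order zero map $\phi_3$ with $1-\phi_3(1)=(1-\phi_1(1))(1-\phi_2(1))$.

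Put $x_0=1-\phi_0(1)$. Take orthogonal full positive contractions $e_1,\dots,e_M$ from Step 2. Choose $C$ with $[1]\le C[e]$ and $[1]\le C[e_l]$ for all $l$, and put $N=2C^2$. Joining $N+1$ copies of $\phi_0$ gives an order zero map $\Phi$ into $U_0^{\otimes(N+1)}$ with $x:=1-\Phi(1)=x_0^{\otimes(N+1)}$.

Let $Y_j$ be obtained from this elementary tensor by replacing its $j$-th factor by $e$. Since $x_0e=0$, the $Y_j$ are orthogonal to each other and to $x$. Also $[x]\le C[Y_j]$. With $p=(\Phi(e_{11})-1/2)_+$ we get
\[
(N+1)[x]\le C\Big[\sum_jY_j\Big]\le C[(\Phi(1)-1/2)_+]=2C[p].
\]
Take $\phi=f_{1/2}(\Phi)\otimes1$ and $y_l=p\otimes e_l$.
\end{proof}

\section{Main results}

\subsection{Reduction near commutative subquotients}
A \emph{test} is a pair $T=(\G,\epsilon)$, where $\G\subset A$ is a compact set of contractions containing $1$, and $\epsilon>0$. A test is made finer by enlarging $\G$ and decreasing $\epsilon$. For a positive contraction $h$, let $\G[h]$ be the compact set of elements $f(h)b$, where $b\in\G$ and $f\colon[0,1]\to[-1,1]$ is $1$-Lipschitz. For positive contractions $h$ and $k$ put
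\[
h\vee k=\min\big(1,\,h+(k-h)_+\big).
\]
This is $\max(h,k)$ when $h$ and $k$ commute.

\begin{definition}
Let $T=(\G,\epsilon)$ be a test and $h\in A$ a positive contraction.

We call $h$ \emph{$T$-thin} if there are positive contractions $g_i\in A$ and order zero maps $\phi_i\colon F_i\to A$, with $F_i$ finite dimensional and $0\le i\le d+1$, such that
\[
\|[h,x]\|,\qquad\|[g_i,x]\|,\qquad\Big\|h\Big(1-\sum_ig_i\Big)\Big\|,\qquad\operatorname{dist}(g_ix,\phi_i(F_i))
\]
are less than $\epsilon$ for all $x\in\G[h]$ and all $i$.

We call $h$ \emph{$T$-good} if there are a test $T'$ and $\epsilon_0<\epsilon$ such that $(\lambda h)\vee k$ is $(\G,\epsilon_0)$-thin for all $\lambda\in[0,1]$ and all $T'$-thin $k$.
\end{definition}

Both properties pass to coarser tests. The element $0$ is always thin, so good elements are thin. If $h$ is $T$-good, so is $\lambda h$ for $\lambda\in[0,1]$.

Let $B$ be small, and let $T_m=(\G_m,\epsilon_m)$ be tests such that $\epsilon_m\to0$ and $B$ lies in the closed span of $\prod_\omega\G_m$. If $k_m$ is $T_m$-thin for each $m$, then $k=(k_m)$ lies in $B^c$, and
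\begin{equation}\label{eq:thin}
\text{there are $g_0,\dots,g_{d+1}$, flat over $\mathrm C^*(B,k)$, with }k\sum_ig_i=k.
\end{equation}

\begin{lemma}\label{lem:max}
If $h$ is $T$-good, there is a test $T''$ such that $h\vee h'$ is $T$-good for every $T''$-good $h'$.
\end{lemma}
\begin{proof}
Let $T'$ and $\epsilon_0$ be as in the definition. Take $T''$ finer than $T'$, containing $h$, and with a small tolerance $\gamma$. Let $h'$ be $T''$-good, and let $k$ be thin for a sufficiently fine test containing $h$ and $h'$. Then $(\lambda h)\vee((\lambda h')\vee k)$ is $(\G,\epsilon_0)$-thin. The elements $h,h',k$ commute pairwise up to $\gamma$. So this element differs from $(\lambda(h\vee h'))\vee k$ by an amount that tends to $0$ with $\gamma$, uniformly in all the data. The quantities in the definition of thinness are uniformly continuous in the element. Hence a small enough $\gamma$ works.
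\end{proof}

\begin{proposition}\label{prop:patch}
Let $\mathcal X$ be a finite union of compact subsets of spectra of commutative subquotients of $A$, viewed as a set of states. For every test $T$ and every $\epsilon'>0$ there is a $T$-good element $h$ with $\rho(h)>1-\epsilon'$ for all $\rho\in\mathcal X$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:max} we may assume that $\mathcal X$ lies in a single spectrum $Y$. Indeed, $h\vee h'$ approximately dominates $h$ and $h'$ when they almost commute. Write $T=(\G,\epsilon)$, and let $J\subset I$ be the ideals associated with $Y$.

\emph{Step 1: construction of $h$.}
The algebra $P=\mathrm C_0((0,1],I/J)$ is stably isomorphic to $\mathrm C_0((0,1]\times Y)$, so it has decomposition rank at most $d+1$ \cite{KW}. Let $(e_m)$ and $(r_l)$ be approximate units of $I$ and $J$ that are quasicentral in $A$. Then $\rho(e_m)\to1$ uniformly on $\mathcal X$. Let $\bar h_m\in P$ be the function $t\mapsto t(e_m+J)$.

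For fixed $m$, choose $(d+2)$-coloured approximations $\bar\phi\bar\psi$ of $P$ with $\bar\phi$ contractive. By the approximate multiplicative domain argument \cite[Lemma 3.6]{KW}, we can arrange that
\[
x\bar\phi(z)\approx\bar\phi(\bar\psi(x)z),\qquad\bar\phi(z)x\approx\bar\phi(z\bar\psi(x)),
\]
uniformly for contractions $z$, for any given finite set of elements $x=f(\bar h_m)a$ with $f\in\mathrm C_0(0,1]$ and $a\in A$.

The formula $f\otimes(a+J)\mapsto(f(1-r_l)a)_l$ defines a $*$-homomorphism $\mathrm C_0((0,1],A/J)\to\bA$ that is an $A$-bimodule map. Compose it with the colours of $\bar\phi$, lift these to order zero maps into $A$, and choose a suitable coordinate $l$. This gives
\[
h_m=(1-r_l)^{1/2}e_m(1-r_l)^{1/2}
\]
and order zero maps $\phi_{i,m}$ into $A$ satisfying the same approximate relations. Note that $\rho(h_m)=\rho(e_m)$ for $\rho\in\mathcal X$.

Let the finite sets exhaust dense sets, and let the errors tend to zero. We obtain $h=(h_m)\in\bA\cap A'$ and cells $\phi_0,\dots,\phi_{d+1}$, not necessarily normalized, with the following property. Put $t_i=\phi_i(1)$. For each $y=f(h)a$ with $f\in\mathrm C_0(0,1]$ and $a\in A$, there are $\sigma_i\in\bF_i$ with $\|\sigma_i\|\le\|f\|\|a\|$ such that
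\begin{equation}\label{eq:patch}
t_iy=yt_i=\phi_i(\sigma_i),\qquad\sum_it_iy=y.
\end{equation}

We claim that $h_m$ is $T$-good for $\omega$-almost all $m$. Suppose not. Let $B$ be a small algebra containing $A$, $h$, and the ranges of the $\phi_i$. Then there are $\lambda_m\in[0,1]$ and elements $k_m$, thin for tests as fine as we like, such that $(\lambda_mh_m)\vee k_m$ is not $(\G,\epsilon/2)$-thin for $\omega$-almost all $m$. So we may assume that $k=(k_m)\in B^c$ satisfies \eqref{eq:thin}, with flat elements $g_i'$. Replace $h$ by $(\lim\lambda_m)h$, which preserves \eqref{eq:patch}, and put $h'=\max(h,k)$. We will show that $h'$ satisfies the conditions for thinness in $\bA$, with cells in place of order zero maps and with arbitrarily small errors. This will be a contradiction.

\emph{Step 2: the new weights.}
Fix $\eta>0$ and put
\[
w=f_\eta(h),\quad W=1-(1-w)(1-f_\eta(k)),\quad u=f_{\eta/4}(k),\quad\tilde u=1-f_{\eta/2}(k).
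\]
Functional calculus in $h$ and $k$ gives
\begin{equation}\label{eq:cutoffs}
\tilde u(1-u)=1-u,\qquad\tilde uWf(h')=\tilde uwf(h)\quad(f\in\mathrm C[0,1]).
\end{equation}
The positive contractions
\[
g_i=(1-u)wt_i+uWg_i'
\]
commute with $A$ and $h'$. Their sum is $W$, and $\|h'(1-W)\|\le\eta$. It remains to place $g_i\G[h']$ close to the range of a single cell.

Fix $i$, drop it from the notation, and fix a small $\delta>0$. Put
\[
\tau=(1-u)t,\qquad\tilde\phi=\tilde u\,f_\delta(\phi).
\]
Then $\tilde\phi$ is a cell, and $\tilde\phi(1)$ is a unit for $(\tau-\delta)_+$. Let $x=f(h')b\in\G[h']$, and let $\sigma$ be the contraction given by \eqref{eq:patch} for $y=wf(h)b$. By \eqref{eq:cutoffs},
\begin{equation}\label{eq:sigma}
(1-u)wtx=(1-u)\phi(\sigma),\qquad\tilde\phi(1)Wx=Wx\tilde\phi(1)=\tilde\phi(\sigma).
\end{equation}

The element $ug'$ is flat over $B_1=\mathrm C^*(B,k)$. Let $\phi'\colon\bF'\to\bA$ and $\psi$ be given for it by Lemma \ref{lem:flat}(i). Then
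\begin{equation}\label{eq:gx}
gx=(1-u)\phi(\sigma)+\phi'(\psi(Wx)).
\end{equation}
Put $\kappa=\psi(1)$, $\beta=\psi(\tau)$, and $\alpha=f_\delta(\psi)\circ\tilde\phi$. The map $\alpha\colon\bF\to\bF'$ has order zero and is an ultraproduct of c.p.c.\ maps. Computing in $\mathrm C_0(0,1]\otimes B_1$, we see that $\kappa$ and $\beta$ commute with each other and with $\alpha(\bF)$, and that $\alpha(1)$ is a unit for $(\beta-\delta)_+$.

\emph{Step 3: there is a projection $q\in\bF'$, commuting with $\kappa$ and $\alpha(\bF)$, such that}
\begin{equation}\label{eq:q}
q\alpha(1)=q,\qquad(1-q)(\beta-2\delta)_+=0.
\end{equation}
By Lemma \ref{lem:stable}, $\alpha$ lifts to order zero maps $\alpha_m\colon F_m\to F_m'$. Let $\pi_m$ be their supporting $*$-homomorphisms, and let $P_m$ be the spectral projection of $\alpha_m(1)$ for $[1/2,1]$. The commuting positive elements $(\beta-\delta)_+$ and $\kappa f_1(\alpha(1))$ are supported under $(P_m)$ and commute with the ultraproduct of the $\pi_m(F_m)$. By averaging, they lie in the ultraproduct of the finite-dimensional algebras $P_mF_m'P_m\cap\pi_m(F_m)'$.

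Lin's theorem \cite{Lin} says that two almost commuting self-adjoint matrices are close to commuting ones, uniformly in the size. So the two elements have commuting self-adjoint lifts in these algebras. Let $q$ be given by the spectral projections of the first lift for $(\delta,\infty)$. Then \eqref{eq:q} holds. Since $q\alpha(1)=q$, the projection $q$ commutes with $\kappa$ and $\alpha(\bF)$.

\emph{Step 4: merging the two cells.}
We have $q=qf_\delta(\kappa)$, because $\alpha(1)\le f_\delta(\kappa)$. Together with \eqref{eq:sigma} and \eqref{eq:q}, this gives
\[
q\psi(\tilde\phi(z))=q\kappa\alpha(z)=\psi(\tilde\phi(z))q,\qquad q\psi(Wx)=q\kappa\alpha(\sigma)=\psi(Wx)q
\]
for $z\in\bF$. By \eqref{eq:module}, $\tilde\phi(z)\phi'(\kappa q)=\phi'(q\kappa\alpha(z))$. Taking adjoints shows that $\phi'(\kappa q)$ commutes with $\tilde\phi(\bF)$. Moreover,
\begin{equation}\label{eq:absorb}
\phi'(q\psi(Wx))=\tilde\phi(\sigma)\phi'(\kappa q).
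\end{equation}
Put $\gamma=\delta^{1/2}$ and
\[
\Phi(z)=\tilde\phi(z)\big((\tau-2\gamma)_++\phi'(\kappa q)\big).
\]
Then $\Phi/2$ has order zero. Also $\tilde\phi(\sigma)(\tau-2\gamma)_+$ is within $2\gamma$ of $(1-u)\phi(\sigma)$.

Lift $(1-q)\kappa$ inside the corner given by $1-q$, and let $p\le1-q$ be given by the spectral projections of the lift for $(2\gamma,\infty)$. Then $\|(1-q-p)\kappa\|\le2\gamma$. Hence $(1-q)\psi(Wx)$ is within $4\gamma$ of $p\psi(Wx)p$. From \eqref{eq:gx} and \eqref{eq:absorb} we get
\begin{equation}\label{eq:merged}
\big\|gx-\Phi(\sigma)-\phi'(p\psi(Wx)p)\big\|\le6\gamma.
\end{equation}

Finally, $\Phi(\bF)$ is orthogonal to $\phi'(p\bF'p)$. Clearly $\phi'(\kappa q)\phi'(p)=0$. Since $p=f_{2\gamma}(\kappa)p$, \eqref{eq:module} gives
\[
(\tau-2\gamma)_+\phi'(p)=\phi'(vp),\qquad v=f_{2\gamma}(\psi)\big((\tau-2\gamma)_+\big).
\]
In the commutative algebra $\mathrm C_0(0,1]\otimes\mathrm C^*(1,\tau)$, with first coordinate $\xi$, the function defining $v$ vanishes unless $\xi>\gamma$ and $\tau>2\gamma$. So it vanishes unless $\xi\tau>2\delta$. Thus $v$ is a limit of left multiples of $(\beta-2\delta)_+$, and $v(1-q)=0$ by \eqref{eq:q}. Hence $vp=0$.

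By Lemma \ref{lem:stable}, the sum of $\Phi/2$ and the restriction of $\phi'$ is a cell on $\bF\oplus p\bF'p$. It does not depend on $x$. Since $\eta$ and $\delta$ are arbitrary, \eqref{eq:merged} gives the contradiction.
\end{proof}

\subsection{Reduction away from commutative subquotients}\label{sec:away}
Let $\bT=(T_m)$ be a sequence of tests. Call an element of $\bA$ \emph{$\bT$-good} if it is represented by $T_m$-good elements. By Lemma \ref{lem:max}, if $h$ is $\bT$-good, then so is $h\vee h'$ whenever $h'$ is good for a sufficiently fine sequence of tests. So when we choose good elements one after another, we can keep their maximum $\bT$-good. We can also make each of them commute with a given small algebra.

\begin{lemma}\label{lem:nochar}
For every $\bT$ and every small $B$ there is a $\bT$-good $h\in B^c$ such that $1-h$ lies in the commutator ideal of $B^c$.
\end{lemma}
\begin{proof}
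We use Lemma \ref{lem:factor} and the notation of its proof. Let $\mathcal X_m$ consist of the characters $\chi$ of the summands in \eqref{eq:Cm}, for all $i$ and $\beta$, such that $\chi((\phi_{i,m}(e_{11}^\beta)-\delta)_+)\ge\delta$. By Proposition \ref{prop:patch} there is a $\bT$-good $h=(h_m)\in\hat B^c$ with $\rho(h_m)>1-1/m$ for $\rho\in\mathcal X_m$.

Put $c_\beta=(\phi_{i,m}(e_{11}^\beta)-2\delta)_+$. Up to an error that tends to zero uniformly in $\beta$, the components of a representative of $c_i(1-h)\in\bC_i$ are $c_\beta^{1/2}(1-h_m)c_\beta^{1/2}$. A character $\chi$ takes the value $\chi(c_\beta)\chi(1-h_m)$ on this element. This value is zero if $\chi\notin\mathcal X_m$, and at most $1/m$ otherwise. By Lemma \ref{lem:ultra}(i), $c_i(1-h)$ lies in the commutator ideal of $\bC_i$. Hence $s(1-h)=\sum_ia_ic_i(1-h)$ lies in the commutator ideal of $B^c$.
\end{proof}

The elements that exhibit the noncommutativity in Lemma \ref{lem:nochar} need not commute with $h$. We correct this by taking the maximum of many independent choices of $h$, placed at different heights.

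\begin{proposition}\label{prop:round}
Put $R=3(n+1)^2$. For every $\bT$ and every small $B$ there are a $\bT$-good $H\in B^c$ and contractions $z_r,z_r'\in B^c\cap\{H\}'$ such that
\begin{equation}\label{eq:round}
\tfrac12(1-2H)_+\le\sum_{r=1}^R\big|[z_r,z_r']\big|^{1/2}.
\end{equation}
\end{proposition}
\begin{proof}
By the $\epsilon$-test, it suffices to obtain \eqref{eq:round} and the commutation with $H$ up to $O(1/N)$ for each large $N$. Apply Lemma \ref{lem:factor} to $B$. Then apply Lemma \ref{lem:nochar} $N$ times, each time to a small algebra containing $\hat B$ and all previous choices. We obtain mutually commuting separable unital subalgebras $V_1,\dots,V_N\subseteq\hat B^c$ and positive contractions $h_l\in V_l$, with $1-h_l$ in the commutator ideal of $V_l$, such that
\[
H=\max_{1\le l\le N}\frac lN\,h_l
\]
is $\bT$-good. Let $D$ be the algebra generated by the $V_l$.

For $0\le j\le N/4+1$, let $u_j$ be the tent function of height one supported on $[(2j-2)/N,(2j+2)/N]$. Let $\Omega_j$ be the open interval $((2j-2)/N,(2j+4)/N)$. Let $D_j$ be the hereditary subalgebra of $D$ generated by the elements $f(H)$ with $f\in\mathrm C_0(\Omega_j)$.

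\emph{Claim: $u_j(H)$ lies in the commutator ideal of $D_j$.}
Otherwise some character of $D_j$ is nonzero on $u_j(H)$. It extends to an irreducible representation of $D$ in which the spectral subspace of $H$ for $\Omega_j$ is a line $\C\xi$. We have $H\xi=t\xi$ with $u_j(t)>0$, so $[t,t+2/N]\subset\Omega_j$. Each $h_l$ commutes with $H$, so $\xi$ is an eigenvector of each $h_l$.

There are two indices $l$ with $t<l/N\le t+2/N$. For at least one of them, the element
\[
H_l=\max_{l'\ne l}\frac{l'}N\,h_{l'}
\]
still satisfies $H_l\xi=t\xi$. The eigenspace of $H_l$ for $t$ is invariant under $V_l$, since $H_l$ commutes with $V_l$. On this eigenspace $t\le H\le l/N$, so it equals $\C\xi$. Thus $V_l$ acts on $\xi$ by a character, and $h_l\xi=\xi$. This gives $t\ge l/N$, a contradiction. The claim is proved.

It follows that $c_iu_j(H)$ lies in the commutator ideal of the hereditary subalgebra $E_{ij}$ of $\bC_i$ generated by $c_iD_j$. Lemma \ref{lem:ultra}(ii) gives contractions $y_{ijl},y'_{ijl}\in E_{ij}$, for $0\le l\le n$, with
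\[
c_iu_j(H)\le\sum_l\big|[y_{ijl},y_{ijl}']\big|^{1/2}+N^{-2}.
\]
Multiply by $a_i$, and note that $a_i|[y,y']|^{1/2}=|[a_iy,a_iy']|^{1/2}$ for $y,y'\in\bC_i$. The elements of $a_iE_{ij}$ lie in $B^c$ and are supported on both sides in the spectral interval $\Omega_j$ of $H$. These intervals are disjoint for indices $j$ that are congruent modulo $3$.

For each $i$, each $l$, and each residue class, let $z_r$ and $z_r'$ be the sums of the $a_iy_{ijl}$ and of the $a_iy'_{ijl}$ over $j$ in that class. This gives $R$ pairs of contractions in $B^c$ that commute with $H$ up to $O(1/N)$. Moreover,
\[
\tfrac12(1-2H)_+\le s\sum_ju_j(H)\le\sum_r\big|[z_r,z_r']\big|^{1/2}+O(1/N).\qedhere
\]
\end{proof}

We use the following criterion of R\o rdam and Winter \cite[Proposition 5.1]{RW}. If a unital C*-algebra admits an order zero map $\phi$ from $\M_2$ with $[1-\phi(1)]\le[(\phi(e_{11})-1/2)_+]$, then it admits a unital $*$-homomorphism from $Z_{2,3}$.

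\begin{proposition}\label{prop:Z}
For every $\bT$, every small $B$, and every $\nu\ge1$, there are a $\bT$-good $H\in B^c$ and an order zero map $\theta\colon Z_{2,3}^{\otimes\nu}\to B^c$ with $\theta(1)=(1-8H)_+$.
\end{proposition}
\begin{proof}
If $H$ is a central positive contraction in a C*-algebra $D$, write $D_{[t]}$ for the quotient by the ideal generated by $(H-t)_+$. If $f\colon[0,1]\to[0,1]$ is continuous and vanishes on $[t,1]$, then multiplication by $f(H)$ is a well-defined order zero map $D_{[t]}\to D$.

We first construct one copy of $Z_{2,3}$. Let $U$ be the universal unital C*-algebra generated by contractions $z_r,z_r'$, for $1\le r\le R$, subject to $\sum_r|[z_r,z_r']|^{1/2}\ge1/4$. It has no characters. Apply Proposition \ref{prop:power} with $M=2(n+1)^2$ to get $L$, $N$, $\phi$ and $y_1,\dots,y_M$.

Let $\hat B$ be as in Lemma \ref{lem:factor}. Apply Proposition \ref{prop:round} $L$ times, each time to a small algebra containing $\hat B$ and all previous choices. We obtain $L$ mutually commuting families in $\hat B^c$, with good elements $H_1,\dots,H_L$, such that $H=\max_jH_j$ is $\bT$-good. The element $H$ is central in the unital algebra $D$ generated by these families. In $D_{[1/4]}$ we have $H_j\le1/4$ for all $j$. So \eqref{eq:round} gives a unital $*$-homomorphism $U^{\otimes L}\to D_{[1/4]}$.

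Compose it with multiplication by $1-f_{1/4}(H)$ to get an order zero map $\mu\colon U^{\otimes L}\to D$. Then $(N+1)[\mu(1-\phi(1))]\le N[\mu(y_l)]$ for all $l$. By Lemma \ref{lem:compare},
\[
[\mu(1-\phi(1))]\le\Big[\sum_l\mu(y_l)\Big]\qquad\text{in }E=B^c\cap\{H\}'.
\]
In $E_{[1/8]}$ the map $\mu$ becomes a unital $*$-homomorphism, and $\mu(\phi(e_{11}))$ is a unit for $\sum_l\mu(y_l)$. The criterion gives a unital $*$-homomorphism $Z_{2,3}\to E_{[1/8]}$. Since $H$ is central and $Z_{2,3}$ is separable, the same is true with $E$ replaced by a separable unital subalgebra containing $H$.

Now do this $\nu$ times, each time with a small algebra containing $B$ and the previous separable subalgebras. Let $H$ be the maximum of the $\nu$ good elements, which we keep $\bT$-good. It is central in the algebra $D'\subseteq B^c$ generated by the $\nu$ commuting subalgebras, and $D'_{[1/8]}$ receives a unital $*$-homomorphism from $Z_{2,3}^{\otimes\nu}$. Compose it with multiplication by $(1-8H)_+$.
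\end{proof}

\subsection{Reduction of the nuclear dimension}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound holds because nuclear dimension does not increase on passing to hereditary subalgebras and quotients, and equals covering dimension for separable commutative algebras. Adjoining a unit changes neither $\dn$ nor $\td$, the latter by Lemma \ref{lem:tdim}(iii). So we may assume that $A$ is unital. Put $d=\td A$, and fix a finite set $\mathcal F\subset A$ and $\epsilon>0$.

By \cite[Theorem 1.1]{DT}, the algebra $Z_{2,3}^{\otimes\infty}$ is $\mathcal Z$-stable. By \cite{OAI}, $\dn(C\otimes\mathcal Z)\le1$ for every separable nuclear $C$. Hence $\dn(A\otimes Z_{2,3}^{\otimes\infty})\le1$. Cones over finite-dimensional algebras are projective, so the order zero maps of an approximation can be perturbed into a finite stage. Thus there are $\nu$, finite-dimensional algebras $F_0',F_1'$, c.p.c.\ maps $\psi_j'\colon A\to F_j'$, and order zero maps $\phi_j'\colon F_j'\to A\otimes Z_{2,3}^{\otimes\nu}$ such that
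\[
\|\phi_0'\psi_0'(a)+\phi_1'\psi_1'(a)-a\otimes1\|<\epsilon\qquad(a\in\mathcal F).
\]

Choose a small algebra $B\supseteq A$, and a sequence $\bT$ fine enough for \eqref{eq:thin} to hold. Let $H$ and $\theta$ be given by Proposition \ref{prop:Z}. The formula $\Theta(a\otimes y)=a\theta(y)$ defines an order zero map $A\otimes Z_{2,3}^{\otimes\nu}\to\bA$. The two maps $\Theta\phi_j'$ have order zero, and
\[
\Big\|\sum_{j=0}^1\Theta\phi_j'\psi_j'(a)-\theta(1)a\Big\|<\epsilon\qquad(a\in\mathcal F).
\]

Put $e=1-\theta(1)=\min(8H,1)$. Since good elements are thin, there are $g_0,\dots,g_{d+1}$, flat over $\mathrm C^*(B,H)$, with $e\sum_ig_i=e$. By Lemma \ref{lem:flat}(i), there are cells $\phi_i$ and ultraproducts $\psi_i$ of c.p.c.\ maps such that
\[
ea=\sum_{i=0}^{d+1}\phi_i\psi_i(e^{1/2}ae^{1/2})\qquad(a\in A).
\]
Add the two decompositions, lift the maps $\Theta\phi_j'$ to sequences of order zero maps, and choose a suitable coordinate. This gives an approximation of $\mathrm{id}_A$, within $\epsilon$ on $\mathcal F$, with $d+4$ colours. Hence $\dn A\le d+3$.
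\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) We may assume that each factor has finite nuclear dimension. Then so does the product. By Lemma \ref{lem:tdim}(iv), its $\td$ is at most $\sum_j\td A_j\le\sum_j\dn A_j$.

(ii) Let $(I_\alpha)$ be the series. By Lemma \ref{lem:tdim}(iii), $\td I_\alpha\le m$ for all $\alpha$. We prove $\dn I_\alpha\le m+3$ by transfinite induction. At a limit ordinal, use the estimate for inductive limits. At a successor, the estimate for extensions gives $\dn I_{\alpha+1}\le2m+4$. This is finite, so Theorem \ref{thm:main} lowers it to $m+3$.

(iii) We may assume $\dim X<\infty$. The crossed product then has finite nuclear dimension by \cite{HW2}, which proves this for all actions of finitely generated virtually nilpotent groups on finite-dimensional spaces. Put $G=\Z^k$. For $V$ in a countable base of $X$ and a subgroup $K\le G$, let
\[
S_{V,K}=\{x\in V:\ gx=x\text{ for }g\in K,\ gx\notin V\text{ for }g\notin K\}.
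\]
This set is closed in $V$ and invariant for the restriction of the transformation groupoid to $V$. So $\mathrm C_0(S_{V,K}\times\hat K)$ is a quotient of the hereditary subalgebra generated by $\mathrm C_0(V)$. Its spectrum has dimension at most $\dim X+k$.

Every primitive ideal is the kernel of an irreducible representation on $\ell^2(Gx)$ induced from a character of a stabilizer $G_x$ \cite[Theorem 8.39]{Wil}. Since $G$ is abelian, the diagonal of any operator in the image is the restriction to $Gx$ of a function in $\mathrm C_0(X)$. If the image contains the compact operators, then $x$ is therefore isolated in its orbit. So $x\in S_{V,G_x}$ for some $V$. Thus the countably many spectra above cover the elementary points. Apply Lemma \ref{lem:tdim}(ii) and Theorem \ref{thm:main}.

(iv) The quotient $\mathrm C^*(G/[G,G])$ gives the lower bound, and the nuclear dimension is finite by \cite{EM}. Primitive ideals of $\mathrm C^*(G)$ are maximal \cite{MR}, so the elementary ones come from finite-dimensional representations. In each dimension $r$, the irreducible representations form finitely many orbits under tensoring with characters of $G$ \cite[Theorem 6.6]{LM}. Each orbit is a compact subset of the locally closed Hausdorff space of $r$-dimensional irreducible representations. It is homeomorphic to a quotient group of the dual of $G/[G,G]$, so it has dimension at most $b$. Apply Lemma \ref{lem:tdim}(ii) and Theorem \ref{thm:main}.
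\end{proof}

\end{document}
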